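\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf1}
\newcommand{\GE}{\Gamma_{\mathrm E}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks[2]
\title[Equilibrium dynamics of the SK model]
{Equilibrium dynamics of the low-temperature Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
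We determine the long-time behavior of stationary Glauber dynamics for
the zero-field Sherrington--Kirkpatrick model at every temperature below
the critical one. As the number of spins grows, the time autocorrelation
converges to a deterministic function, which is characterized by a
self-consistent process for one spin. Its limit at infinite time, the
Edwards--Anderson order parameter, is the largest point $Q$ in the support
of the Parisi measure $\mu$. The distance to this limit is asymptotic to a
constant multiple of $t^{-a}$, where $a\in(0,1/2)$ solves
$\Gamma(1-a)^2/\Gamma(1-2a)=\mu([0,Q))$ and $\Gamma$ is Euler's gamma
function. This proves the relaxation law predicted by Sompolinsky and
Zippelius.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:introduction}

Edwards and Anderson defined the order parameter of a spin glass through
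its dynamics \cite{EA}. One lets a large system evolve in equilibrium and
measures the correlation between a spin and the same spin a long time
later. This correlation vanishes in a paramagnet and is positive when the
spins are frozen. Parisi's solution \cite{Parisi} of the
Sherrington--Kirkpatrick (SK) model \cite{SK} is built on a static order
parameter instead, a probability measure $\mu$ on $[0,1]$. At zero field
this measure is now well understood. Lopatto showed that below the
critical temperature its support is an interval $[0,Q]$ and that it has
an atom at $Q$ \cite{Lopatto}. Aronow and Lopatto showed that $\mu$ is the
limiting law of the absolute overlap, and that every pure state has
self-overlap $Q$ \cite{AL}.

Two predictions connect these static objects to the dynamics. The first
is that the Edwards--Anderson parameter equals $Q$, so that the dynamics
sees no finer decomposition of the Gibbs measure than its pure states.
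This is a special property of the SK model, and it is expected to fail
for $p$-spin models in a range of temperatures \cite{KT}. The second is
due to Sompolinsky and Zippelius \cite{SZ81,SZ82}. It states that the
entire low-temperature phase is dynamically critical. The correlation
should approach its limit as a power of time, with an exponent that
depends on the temperature and is determined by static quantities through
a ratio of gamma functions.

We prove both predictions at every temperature below the critical one. We
first derive a closed equation for the limiting autocorrelation, in which
the Parisi solution enters through the law of a frozen field. We then
solve this equation asymptotically.

\subsection{Model and limiting objects}
Fix $\beta>1$ throughout. Let $(J_{ij})_{i<j\le N}$ be independent
centered Gaussian variables of variance $1/N$, and set $J_{ji}=J_{ij}$
and $J_{ii}=0$. For $\sigma\in\{-1,1\}^N$, define
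\[
 H_N(\sigma)=\sum_{i<j}J_{ij}\sigma_i\sigma_j,\qquad
 G_N(\sigma)=\frac{e^{\beta H_N(\sigma)}}{\sum_\tau e^{\beta H_N(\tau)}},\qquad
 Y_i(\sigma)=\beta\sum_jJ_{ij}\sigma_j.
\]
We call $Y_i$ the \emph{local field} at site $i$. The overlap of two
vectors in $\R^N$ is $R(w,w')=w\cdot w'/N$.

In the \emph{Glauber dynamics}, every site carries an independent Poisson
clock of rate one. When the clock at $i$ rings, $\sigma_i$ is replaced by
a sign drawn from $p(\,\cdot\mid Y_i(\sigma))$, where
\[
 p(\eps\mid y)=\frac{e^{\eps y}}{2\cosh y},\qquad \eps\in\{-1,1\}.
\]
We draw $\sigma(0)$ from $G_N$, so that the process $\sigma(t)$ is
stationary and reversible given $J$. Its autocorrelation is
\[
 C_N(t)=R(\sigma(0),\sigma(t)).
\]
Convergence in probability refers to the joint law of the disorder, the
initial configuration, and the updates.

Let $\mu$ be the Parisi measure at inverse temperature $\beta$, and let
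$(X_q)_{0\le q\le1}$ be the Parisi diffusion. Both are recalled in
Section~\ref{sec:static}. By \cite[Theorem~1.1]{Lopatto}, there is $Q>0$
such that
\begin{equation}\label{eq:frsb}
 \supp\mu=[0,Q],\qquad \mu(\{Q\})>0.
\end{equation}
Hence the number
\begin{equation}\label{eq:lambda}
 \lambda=\mu([0,Q)),
\end{equation}
called the \emph{breaking point} in physics, belongs to $(0,1)$.

The limiting dynamics is that of one spin in a fluctuating field. Let
$x\in\R$, and let $g:\R\to\R$ be continuous, even, and positive definite.
Take a centered stationary Gaussian process $\eta$ with covariance $g$, a
Poisson clock of rate one, and a sign $\eps(0)$ with mean $\tanh x$, all
independent. When the clock rings at time $t$, draw a new value of $\eps$
from $p(\,\cdot\mid Y(t))$, where
\begin{equation}\label{eq:single-spin}
 Y(t)=x+\eta(t)+g(t)\eps(0)+\int_0^t\eps(r)\,d_r\,g(t-r).
\end{equation}
The integral is a finite sum, since $\eps$ is a step function. We write
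\[
 c_g(t;x)=\E[\eps(0)\eps(t)]
\]
for the autocorrelation of this process.

\subsection{Limiting correlation, plateau, and relaxation exponent}
Our first theorem identifies the thermodynamic limit.

\begin{theorem}\label{thm:limit}
There is exactly one continuous even function $C$ such that $C-Q$ is
positive definite and
\begin{equation}\label{eq:self-consistent}
 C(t)=\E\,c_g(t;X_Q)\quad(t\ge0),\qquad g=\beta^2(C-Q).
\end{equation}
This function is completely monotone on $(0,\infty)$. For every
$T<\infty$,
\[
 \sup_{0\le t\le T}|C_N(t)-C(t)|\longrightarrow0
 \quad\text{in probability}.
\]
\end{theorem}

The Edwards--Anderson order parameter is $\lim_{t\to\infty}C(t)$.

\begin{theorem}\label{thm:plateau}
We have $\lim_{t\to\infty}C(t)=Q$. Moreover, $C_N(t_N)\to Q$ in
probability whenever $t_N\to\infty$ and $t_N/N\to0$.
\end{theorem}

Write $\GE$ for Euler's gamma function and put
\begin{equation}\label{eq:Lambda}
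 \lambda(b)=\frac{\GE(1-b)^2}{\GE(1-2b)},\qquad 0<b<\tfrac12.
\end{equation}
Since $\log\GE$ is strictly convex, $\lambda(b)$ decreases strictly from
$1$ to $0$ on this interval. Our main result is the following.

\begin{theorem}\label{thm:exponent}
Let $a\in(0,1/2)$ be the unique solution of
\[
 \frac{\GE(1-a)^2}{\GE(1-2a)}=\mu([0,Q)).
\]
There is a constant $c_\beta\in(0,\infty)$ such that
\[
 C(t)=Q+(c_\beta+o(1))\,t^{-a}\qquad\text{as }t\to\infty.
\]
\end{theorem}

In particular, $C-Q$ is not even square integrable, so the relaxation
time within a pure state is infinite for every $\beta>1$. The theorem also
shows that the mass of the atom of $\mu$ at $Q$ can be read off from the
decay of correlations in a single sample. We treat only zero field and
the stationary process; aging after a quench is not addressed.

\subsection{Proof ideas}

\subsubsection{Previous approaches}
Sompolinsky and Zippelius worked with soft spins and Langevin dynamics,
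and obtained the exponent by perturbation theory at low frequency
\cite{SZ81,SZ82}. Sommers gave a corresponding formalism for Glauber
dynamics \cite{Sommers}. The same relation between the exponent and the
gamma function is central to the mode-coupling theory of glasses
\cite{Gotze}. The expression of its parameter $\lambda$ through static
replica quantities, including the breaking point, is discussed by Parisi
and Rizzo \cite{PR}. These derivations for the SK model are not rigorous,
and they assume the power-law form of the decay.

Self-consistent single-spin limits were proved for initial conditions
independent of the disorder by Ben Arous and Guionnet for Langevin
dynamics \cite{BG} and by Grunwald for Glauber dynamics \cite{Grunwald}.
In spherical models the correlation and response functions satisfy closed
integro-differential equations. Dembo, Guionnet, and Mazza analyzed their
long-time behavior at high temperature \cite{DGM}, and Dembo and Subag
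derived them for Gibbs initial conditions with at most one step of
replica symmetry breaking \cite{DS}. For Ising spins, recent work gives a
spectral gap for $\beta<1$ \cite{OAIgap}, the mixing exponent at $\beta=1$
\cite{OAIcritical}, and slow mixing at low temperature \cite{Sellke}. We
know of no earlier proof of any of
Theorems~\ref{thm:limit}--\ref{thm:exponent} at any $\beta>1$.

\subsubsection{Ideas of the present proof}
A Gibbs initial condition depends on the disorder, and at low temperature
this dependence is not explicit. We handle it by removing one spin. Given
the trajectory of the others, the field on the removed spin is Gaussian.
As in \cite{BG,Grunwald}, a change of measure describes the reaction of
the other spins. The normalizing constant of the Gibbs measure depends
essentially on a single frozen component of the field, and the theorem
of Aronow and Lopatto \cite{AL} gives the variance of that component. We
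find its law by deconvolution from the empirical law of the local fields.
To compute that empirical law, we adapt the pressure comparison of
\cite{AL} to a perturbation that depends on the disorder. As in
\cite{AL}, exchangeability of the sites then closes the equations.

Because $g$ is completely monotone, the process \eqref{eq:single-spin} is
a spin coupled reversibly to Ornstein--Uhlenbeck modes. Representations
of this kind are classical \cite{Zwanzig}, and one was used in \cite{FKLLS}
to find the fixed point of a replica-symmetric Langevin dynamics. We
project the spin onto linear functions of the modes, following Mori's
method \cite{Mori}, and estimate the remainder by a variational argument.
Put
\begin{equation}\label{eq:Ak}
 A_k(s)=s\int_0^\infty e^{-st}g(t)^k\,dt,\qquad
 m=\tanh x,\quad m_1=1-m^2,\quad m_2=-2mm_1.
\end{equation}
The result is that, for small $s$,
\[
 s\int_0^\infty e^{-st}\bigl(c_g(t;x)-m^2\bigr)\,dt
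 \approx m_1^2A_1-m_1^3A_1^2+\tfrac12m_2^2A_2.
\]
The error bounds require no assumption on how $g$ decays. After averaging
over $x=X_Q$, the linear terms in \eqref{eq:self-consistent} cancel,
because the support of $\mu$ accumulates at $Q$. What remains is
$A_1^2\sim\lambda A_2$.

It is then necessary to show that this relation forces a power law. Every
scaling limit $h$ of $g$ solves $h*h=\lambda\int_0^{\,\cdot}h^2$. We rewrite
this equation as a statement about the area of a planar region that is
monotone in $h$. Comparing a solution with its dilates, in the manner of
the sliding method \cite{BN}, shows that $h$ is a pure power. A
quantitative form of the same comparison removes the slowly varying
factor.

\subsubsection{Outline of the proof}
Section~\ref{sec:static} contains the static input.
Section~\ref{sec:cavity} carries out the dynamical cavity computation and
proves Theorem~\ref{thm:limit}. Section~\ref{sec:expansion} gives the
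low-frequency expansion and proves Theorem~\ref{thm:plateau}.
Section~\ref{sec:exponent} proves Theorem~\ref{thm:exponent}. The letters
$L$ and $c$ denote finite positive constants that may change from line to
line. They depend only on $\beta$ and on the time horizon or test function
under discussion.

\section{Static estimates}\label{sec:static}
Section~\ref{subsec:scalar} recalls the Parisi diffusion and derives the
scalar identities that determine the plateau and the exponent.
Section~\ref{subsec:fields} computes the empirical law of the local
fields. Section~\ref{subsec:subspace} constructs a low-dimensional
subspace that carries the frozen part of a configuration.

\subsection{The Parisi diffusion}\label{subsec:scalar}
For a probability measure $\mu$ on $[0,1]$ with distribution function
$\alpha$, let $\Phi$ solve
\[
 \partial_q\Phi=-\frac{\beta^2}2\bigl(\Phi_{xx}+\alpha\Phi_x^2\bigr),
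 \qquad \Phi(1,x)=\log(2\cosh x).
\]
The Parisi measure is the unique minimizer of
$\Phi(0,0)-\frac{\beta^2}2\int_0^1q\alpha(q)\,dq$ \cite{AC}. The minimum
$P$ is the limit of $N^{-1}\E\log\sum_\sigma e^{\beta H_N(\sigma)}$
\cite{Guerra,Talagrand}. From now on $\mu$ is this minimizer. With $B$ a
standard Brownian motion, set
\[
 dX_q=\beta^2\alpha(q)\Phi_x(q,X_q)\,dq+\beta\,dB_q,\qquad X_0=0,\qquad
 \Gamma(q)=\E\Phi_x(q,X_q)^2.
\]

We use the following facts, which are collected in \cite[Section~2]{AL}.
The function $\Phi(q,\cdot)$ is even and convex, and its first three
spatial derivatives are bounded and jointly continuous. We have $Q<1$ and
$\Gamma(q)=q$ on $\supp\mu$. Writing $V_q=\Phi_{xx}(q,X_q)$,
\begin{equation}\label{eq:ito}
 \Gamma'(q)=\beta^2\E V_q^2,\qquad
 dV_q=-\beta^2\alpha(q)V_q^2\,dq+\beta\Phi_{xxx}(q,X_q)\,dB_q.
\end{equation}
The law of $(X_q)_{q\le Q}$ has density
\begin{equation}\label{eq:path-density}
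 \exp\Bigl\{\Phi(Q,W_Q)-\int\Phi(q,W_q)\,\mu(dq)\Bigr\}
\end{equation}
with respect to the law of $W=\beta B$. For $q\ge Q$, the function
$\Phi(q,x)-\log\cosh x$ does not depend on $x$. Consequently, the
transition density from $X_Q=x$ to $X_q=y$ is
\begin{equation}\label{eq:transition}
 \mathsf p_v(x,y)=e^{-v/2}\,\frac{\cosh y}{\cosh x}\,\varphi_v(y-x),
 \qquad v=\beta^2(q-Q),
\end{equation}
where $\varphi_v$ is the $N(0,v)$ density. This is also the density of
$y=x+v\eps+\sqrt v\,\zeta$, where $\eps$ is a sign with mean $\tanh x$ and
$\zeta$ is an independent standard Gaussian variable. Given $y$, the sign
$\eps$ has mean $\tanh y$.

\begin{lemma}\label{lem:scalar}
Evaluate the quantities $m,m_1,m_2$ of \eqref{eq:Ak} at $x=X_Q$. Then
\begin{equation}\label{eq:marginal}
 \E m^2=Q,\qquad \beta^2\E m_1^2=1,\qquad \E m_2^2=2\lambda\,\E m_1^3.
\end{equation}
Moreover, $\Gamma(q)<q$ for every $q\in(Q,1]$.
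\end{lemma}

\begin{proof}
At time $Q$, the first three spatial derivatives of $\Phi$ are
$m,m_1,m_2$. By \eqref{eq:frsb}, $\Gamma(q)=q$ on $[0,Q]$, so
$\beta^2\E V_q^2=1$ there. This gives the first two identities. Applying
It\^o's formula to $V_q^2$ in \eqref{eq:ito} gives
\[
 \E\Phi_{xxx}(q,X_q)^2=2\alpha(q)\,\E V_q^3
 \quad\text{for almost every }q\in(0,Q).
\]
The third identity follows on letting $q\uparrow Q$.

By \eqref{eq:path-density}, $X_Q$ has density $\psi(x)\cosh x$, where
\[
 \psi(x)=c\,\varphi_{\beta^2Q}(x)\,
 \E\exp\Bigl\{-\int\Phi\bigl(q,qx/Q+W^{\rm br}_q\bigr)\,\mu(dq)\Bigr\}
\]
and $W^{\rm br}$ is the bridge of $W$ on $[0,Q]$. The exponent is jointly
concave in $x$ and $W^{\rm br}$. Approximate the integral by finite sums
and apply Pr\'ekopa's theorem that marginals of log-concave functions are
log-concave \cite{Prekopa}. This shows that $\psi$ is log-concave, and it
is even by symmetry. The convolution $\psi*\sech^3$ is then even and
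log-concave, so it is largest at the origin. For $q>Q$,
\eqref{eq:ito} and \eqref{eq:transition} give
\[
 \Gamma'(q)=\beta^2\E\sech^4X_q
 =\beta^2e^{-v/2}\int(\psi*\sech^3)(y)\,\varphi_v(y)\,dy
 \le e^{-v/2}\,\Gamma'(Q)<1.
\]
Since $\Gamma(Q)=Q$, this proves the last assertion.
\end{proof}

\subsection{The empirical law of the local fields}\label{subsec:fields}

\begin{proposition}\label{prop:fields}
Let $\psi:\R\to\R$ be smooth and bounded, with two bounded derivatives.
If $\sigma$ is drawn from $G_N$, then
$N^{-1}\sum_i\psi(Y_i(\sigma))\to\E\psi(X_1)$ in probability.
\end{proposition}

\begin{proof}
For this proof, give $J$ independent diagonal entries of variance $2/N$,
and write $H_N=\frac12\sigma\cdot J\sigma$ and $Y=\beta J\sigma$. This does
not change $G_N$, and it changes the local fields uniformly by $o(1)$ in
probability. Put
\[
 F_N(\theta)=\frac1N\log\sum_\sigma
 \exp\Bigl\{\beta H_N(\sigma)+\theta\sum_i\psi(Y_i(\sigma))\Bigr\}.
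\]
We claim that
\begin{equation}\label{eq:pressure}
 \E F_N(\theta)\le P+\theta\,\E\psi(X_1)+L\theta^2+L/N
 \qquad(|\theta|\le1).
\end{equation}

We use Guerra's interpolation \cite{Guerra} in the cascade form of
\cite[Lemma~3.3]{AL}, with one replica. The truncation of the cascade and
the passage from step functions to general $\alpha$ are justified there.
Thus we may replace $\alpha$ by a step function with strictly increasing
values in $(0,1)$. Let $(v_\gamma)$ be the associated cascade weights. Let
$q(\gamma,\gamma')\in[0,1]$ be the level at which two leaves separate, with
$q(\gamma,\gamma)=1$. Take independent centered Gaussian processes
$Z_1,\ldots,Z_N$ on the leaves with covariance $q$, and an independent
process $y$ with covariance $q^2/2$. For $0\le t\le1$, set
\begin{align*}
 E^t(\sigma,\gamma)&=\beta\sqrt t\,\bigl(H_N(\sigma)+\sqrt N\,y(\gamma)\bigr)
   +\beta\sqrt{1-t}\,Z(\gamma)\cdot\sigma,\\
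 Y^t(\sigma,\gamma)&=\beta\sqrt t\,J\sigma+\beta\sqrt{1-t}\,Z(\gamma),\\
 \mathcal F(t)&=\frac1N\E\log\sum_{\sigma,\gamma}v_\gamma
   \exp\Bigl\{E^t(\sigma,\gamma)+\theta\sum_i\psi(Y_i^t(\sigma,\gamma))\Bigr\}.
\end{align*}

Consider two states $(\sigma,\gamma)$ and $(\sigma',\gamma')$, and put
$d=R(\sigma,\sigma')-q(\gamma,\gamma')$. Let primes denote evaluation at the
second state. The $t$-derivatives of the covariances of $(E^t,E^{t\prime})$,
$(Y_i^t,E^{t\prime})$, and $(Y_i^t,Y_j^{t\prime})$ are $\beta^2$ times
\[
 Nd^2/2,\qquad d\,\sigma_i',\qquad d\,\delta_{ij}+\sigma_i'\sigma_j/N,
\]
respectively. Let $w_i$ be the derivative of $\psi$ at $Y_i^t$, and define
\[
 \mathcal T_{12}=\tfrac12d^2+\theta d\bigl(R(w,\sigma')+R(\sigma,w')\bigr)
 +\theta^2\bigl(d\,R(w,w')+R(w,\sigma')R(\sigma,w')\bigr).
\]
Let $\mathcal T_{11}$ be the same expression with the two states equal, in
which case $d=0$. Gaussian integration by parts gives
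\[
 \mathcal F'(t)=\frac{\beta^2}2\,
 \E\langle\mathcal T_{11}-\mathcal T_{12}\rangle_t+O(1/N),
\]
where the brackets average over two independent states and the error
contains the second derivative of $\psi$. We have
$\mathcal T_{11}\le L\theta^2$. Completing the square in $d$ gives
$\mathcal T_{12}\ge-L\theta^2$. Hence $\mathcal F'\le L\theta^2+L/N$.

At $t=1$,
\[
 \mathcal F(1)=\E F_N(\theta)+\frac{\beta^2}2\int_0^1q\alpha(q)\,dq.
\]
At $t=0$ the sites decouple, and $\mathcal F(0)$ is the value of the
Parisi recursion with terminal function $\log(2\cosh x)+\theta\psi(x)$.
Subtract the recursion with $\theta=0$. Each step for the difference has
the form $f\mapsto\alpha^{-1}\log\E e^{\alpha f}$, where the expectation is
over a transition of $X$. Since $\alpha\le1$, this is at most $\log\E e^f$.
Therefore
\[
 \mathcal F(0)\le\Phi(0,0)+\log\E e^{\theta\psi(X_1)}
 \le\Phi(0,0)+\theta\,\E\psi(X_1)+L\theta^2,
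\]
and \eqref{eq:pressure} follows.

As a function of standard Gaussian coordinates, $F_N(\theta)$ is
Lipschitz with constant $L/\sqrt N$. Thus
$F_N(\theta)-\E F_N(\theta)\to0$ in probability. For $\delta>0$ and
$0<\theta\le1$, Markov's inequality gives
\[
 \frac1N\log G_N\Bigl(\frac1N\sum_i\psi(Y_i)\ge\E\psi(X_1)+\delta\Bigr)
 \le F_N(\theta)-F_N(0)-\theta(\E\psi(X_1)+\delta).
\]
The right side is at most $-\theta\delta+L\theta^2+o(1)$ in probability,
and is negative for small $\theta$. Applying the same argument to $-\psi$
finishes the proof.
\end{proof}

\subsection{The frozen subspace}\label{subsec:subspace}
Let $G_N^\circ$ be the Gibbs measure obtained from the system of size
$N+1$ by deleting its last site. We need two results of Aronow and
Lopatto. By \cite[Theorem~1.2]{AL}, the off-diagonal overlaps of
independent samples from $G_N$ converge jointly in law to
$(v^i\cdot v^j)$. Here the $v^i$ are independent samples from a random
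probability measure $G$ on a Hilbert space, and $G$ is almost surely
supported on $\{|v|^2=Q\}$. By \cite[Appendix~B.2]{AL}, the same limit
holds for $G_N^\circ$.

For either measure, write $\langle\cdot\rangle$ for the Gibbs average and
put $\mathsf T_N=\langle\tau\tau^{\mathsf T}\rangle/N$. This matrix is
positive semidefinite with trace one. Given $\delta_N>0$, let $\Pi$ be its
spectral projection onto $[\delta_N,1]$, and let $\Pi^\perp=I-\Pi$. Then
\begin{equation}\label{eq:rank}
 \operatorname{rank}\Pi\le1/\delta_N,\qquad
 \bigl\langle R(\Pi^\perp\tau,\Pi^\perp\tau')^2\bigr\rangle
 =\tr(\mathsf T_N^2\Pi^\perp)\le\delta_N.
\end{equation}

\begin{lemma}\label{lem:subspace}
If $\delta_N\to0$ sufficiently slowly and $\sigma$ is drawn from the Gibbs
measure, then $|\Pi\sigma|^2/N\to Q$ in probability.
\end{lemma}

\begin{proof}
Let $\nu_N$ be the spectral measure of the unit vector $\sigma/\sqrt N$
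with respect to $\mathsf T_N$. Its moment of order $k\ge1$ is the average
of
\[
 R(\sigma,\tau^1)R(\tau^1,\tau^2)\cdots R(\tau^k,\sigma)
\]
over independent samples $\tau^1,\ldots,\tau^k$. Mixed moments of these
quantities are expectations of polynomials in off-diagonal overlaps.
Hence $\nu_N$ converges in law to $\nu+(1-Q)\delta_0$, where $\nu$ is the
spectral measure of a sample $v$ from $G$ with respect to
$\mathsf T=\int w\otimes w\,G(dw)$. The measure $\nu$ has mass $Q$. It has
no atom at zero, because $G$-almost every $v$ is orthogonal to
$\ker\mathsf T$. Thus $\nu_N([\delta,1])\to Q$ in probability as
$N\to\infty$ and then $\delta\downarrow0$. Since
$|\Pi\sigma|^2/N=\nu_N([\delta_N,1])$, a diagonal argument completes the
proof.
\end{proof}

The vector $\Pi\sigma$ moves slowly under the stationary dynamics. The
Dirichlet form of $\sigma\mapsto e\cdot\sigma$ is at most $|e|^2$, so
$\E(e\cdot(\sigma(t)-\sigma(0)))^2\le2t$ for a unit vector $e$ depending
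only on $J$. Summing over an orthonormal basis of the range of $\Pi$ gives
\begin{equation}\label{eq:frozen}
 \E|\Pi(\sigma(t)-\sigma(0))|^2\le2t/\delta_N.
\end{equation}
We always take $\delta_N$ as in Lemma~\ref{lem:subspace}, with
$N\delta_N\to\infty$.

\section{The limiting single-spin dynamics}\label{sec:cavity}
We do not know in advance that the correlation is nonrandom, so we first
work with functions of two times. Section~\ref{subsec:two-time} states
the equations for these functions and proves uniqueness.
Section~\ref{subsec:cavity} finds the law of the trajectory at one site,
conditional on site averages. Section~\ref{subsec:closing} closes the
equations and proves Theorem~\ref{thm:limit}. Fix a time horizon $T$.

\subsection{Two-time equations}\label{subsec:two-time}
Let $\Lambda=(C,K)$ be a pair of bounded measurable functions on
$\{0\le r\le t\le T\}$, and extend $C$ symmetrically. For $x\in\R$ we
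define a single-spin law, with expectation $\mathbf E_{\Lambda,x}$. Let
$t_0=0$, and let $t_1<\cdots<t_n$ be the rings of a Poisson clock in
$[0,T]$. Given these times, let $(\eta_j)_{0\le j\le n}$ be centered
Gaussian with covariance matrix $(\beta^2(C(t_j,t_l)-Q))_{j,l}$. If this
matrix is not positive semidefinite, use its positive part. Let $\eps_0$
be an independent sign with mean $\tanh x$, and put
\begin{equation}\label{eq:two-time-field}
 Y_j=x+\eta_j+\beta^2\bigl(C(t_j,0)-Q\bigr)\eps_0
 +\beta^2\sum_{l<j}\eps_l\bigl(K(t_j,t_{l+1})-K(t_j,t_l)\bigr).
\end{equation}
For $j\ge1$, the sign $\eps_j$ is drawn from $p(\,\cdot\mid Y_j)$. Let
$\eps(t)$ be the corresponding step function, and set
\[
 M(t)=\sum_{j\ge1:\,t_j\le t}(\eps_j-\tanh Y_j).
\]

Call $\Lambda$ \emph{admissible} if it is continuous and $C-Q$ is a
positive semidefinite kernel. The two-time equations are
\begin{equation}\label{eq:two-time}
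 C(t,r)=\E\,\mathbf E_{\Lambda,X_Q}[\eps(t)\eps(r)],\qquad
 K(t,r)=\E\,\mathbf E_{\Lambda,X_Q}[\eps(t)M(r)].
\end{equation}
The process \eqref{eq:single-spin} is the special case
\begin{equation}\label{eq:stationary-data}
 \beta^2(C(t,r)-Q)=g(t-r),\qquad \beta^2K(t,r)=g(t-r)-g(t).
\end{equation}

\begin{lemma}\label{lem:volterra}
Let $\Lambda,\Lambda'$ be admissible, and let $\Delta(t)$ be the supremum
of $|C-C'|+|K-K'|$ over pairs of times at most $t$. For $r\le t\le T$,
$x\in\R$, and $f=\eps(t)\eps(r)$ or $f=\eps(t)M(r)$,
\[
 |\mathbf E_{\Lambda,x}f-\mathbf E_{\Lambda',x}f|\le L\int_0^t\Delta(t')\,dt'.
\]
Consequently, \eqref{eq:two-time} has at most one admissible solution, and
\eqref{eq:self-consistent} has at most one solution in the class of
Theorem~\ref{thm:limit}.
\end{lemma}

\begin{proof}
Condition on the rings $t_1<\cdots<t_n$ in $[0,t]$. If $n=0$, the two
expectations agree. Otherwise each is a sum, over $2^{n+1}$ sign
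sequences, of Gaussian expectations of
$p(\eps_0\mid x)f\prod_{j\ge1}p(\eps_j\mid Y_j)$. The first two derivatives
of this function in the $Y_j$ are bounded by a polynomial in $n$.
Interpolating between the two Gaussian means and covariances bounds the
difference by $L3^n\Delta(t_n)$. Averaging over the clock gives
\[
 \E[3^n\Delta(t_n);\,n\ge1]
 =3\int_0^te^{2t'}e^{-(t-t')}\Delta(t')\,dt',
\]
which proves the inequality. For two solutions of \eqref{eq:two-time}, we
obtain $\Delta(t)\le L\int_0^t\Delta$, so $\Delta=0$ by Gronwall's lemma.
The same argument applies to \eqref{eq:self-consistent}, since $C$
determines $K$ through \eqref{eq:stationary-data}.
\end{proof}

\subsection{The trajectory of an added spin}\label{subsec:cavity}
Consider the stationary dynamics of the system of size $N+1$. Let $M_i(t)$
be the sum of $\sigma_i-\tanh Y_i$ over the updates of site $i$ in $(0,t]$,
evaluated just after each update. Define $\Lambda_N$ to be the pair of
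functions
\begin{equation}\label{eq:empirical}
 \frac1{N+1}\sum_{i\le N+1}\sigma_i(t)\sigma_i(r),\qquad
 \frac1{N+1}\sum_{i\le N+1}\sigma_i(t)M_i(r).
\end{equation}
Let $n_i$ count the updates of site $i$ in $[0,T]$. Then $|M_i|\le2n_i$.
The number of all updates in a time interval, divided by $N$, converges
uniformly to the length of the interval. By Cauchy--Schwarz, $\Lambda_N$ is
therefore asymptotically equicontinuous. It is tight for the uniform
norm, and its limits are continuous.

In the rest of this subsection, $\sigma$ denotes the first $N$ spins. Let
$t_1<\cdots<t_n$ be the updates of the last site in $[0,T]$, let $t_0=0$,
and let $\eps_j$ be the last spin at time $t_j$. The local field at the
last site is $b\cdot\sigma$, where $b_i=\beta J_{i,N+1}$ has variance
$\beta_N^2/N$ and $\beta_N^2=\beta^2N/(N+1)$. Let $\Pi$ be the projection of
Section~\ref{subsec:subspace} for $G_N^\circ$, and set
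\[
 x_N=b\cdot\Pi\sigma(0).
\]

\begin{proposition}\label{prop:cavity}
The sequence $x_N$ is tight, and every limit of $\Lambda_N$ is almost
surely admissible. Let $\Psi(\Lambda,x)$ be bounded and uniformly
continuous. Let $f$ be a bounded function of the update times, spins, and
local fields $(t_j,\eps_j,b\cdot\sigma(t_j))_{0\le j\le n}$ at the last
site, and suppose that $f$ is Lipschitz in the fields. Then
\begin{equation}\label{eq:cavity}
 \E\bigl[\Psi(\Lambda_N,x_N)\,\bigl(f-\mathbf E_{\Lambda_N,x_N}f\bigr)\bigr]
 \longrightarrow0.
\end{equation}
\end{proposition}

\begin{proof}
\emph{1. The likelihood ratio.}
Define a reference law $\Prob^\circ$ as follows. The disorder and the
clocks have their original law. The first $N$ spins follow the stationary
dynamics of $G_N^\circ$, with local fields $Y_i^\circ$. The signs $\eps_j$
are independent and uniform. Under $\Prob^\circ$, the vector $b$, the path
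$\eps(\cdot)$, and the reduced system with its trajectory are mutually
independent. The density of the true law with respect to $\Prob^\circ$ is
\begin{equation}\label{eq:density}
 D=\frac{e^{\eps_0b\cdot\sigma(0)}}{Z}\,
 \prod_{j=1}^n2p\bigl(\eps_j\mid b\cdot\sigma(t_j)\bigr)
 \prod_{(i,t)}
 \frac{p(\sigma_i(t)\mid Y_i^\circ+b_i\eps(t))}{p(\sigma_i(t)\mid Y_i^\circ)},
 \qquad Z=\langle\cosh(b\cdot\tau)\rangle\ge1.
\end{equation}
The last product is over the updates of the first $N$ sites in $[0,T]$,
and the brackets refer to $G_N^\circ$.

The event $\{|b|^2\le2\beta^2,\ \max_i|b_i|\le1\}$ has the same probability
under both laws, and this probability tends to one. On this event, an
update at $i$ multiplies the conditional second moment of the last
product by at most $1+Lb_i^2$. The second moment of that product, given
the disorder, $\sigma(0)$, and $\eps(\cdot)$, is therefore at most
$\exp(LT|b|^2)$. The middle product is at most $2^n$, and
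$b\cdot\sigma(0)$ is Gaussian with bounded variance. Hence $D$ is uniformly
integrable. In particular, a quantity that is tight, or tends to zero in
probability, under $\Prob^\circ$ has the same property under the true law.
This proves tightness of $x_N$. Below, $o(1)$ denotes convergence to zero
in $\Prob^\circ$-probability.

\emph{2. Expansion of the likelihood ratio.}
Define $M_i^\circ$ as $M_i$, using the fields $Y_i^\circ$. Under
$\Prob^\circ$ these are martingales without common jumps. Put
\[
 \Xi=\int_0^T\eps(t)\,dM^\circ(t)\in\R^N,
\]
and let $k_i\le n_i$ be the sum of $\sech^2Y_i^\circ$ over the updates of
site $i$. By Taylor's formula, the logarithm of the last product in
\eqref{eq:density} is
\[
 b\cdot\Xi-\frac12\sum_ib_i^2k_i+O\Bigl(\sum_i|b_i|^3n_i\Bigr).
\]
The error is $o(1)$. Since $b$ is independent of $(k_i)$, we may replace
$b_i^2$ by $\beta_N^2/N$ at a cost $o(1)$. The variables $\Xi_i^2-k_i$ are
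terminal values of orthogonal martingales with bounded second moments.
Hence $N^{-1}\sum_ik_i=|\Xi|^2/N+o(1)$, and the logarithm equals
\begin{equation}\label{eq:lan}
 b\cdot\Xi-\frac{\beta_N^2|\Xi|^2}{2N}+o(1).
\end{equation}
Also, $|\Xi|^2\le(T+1)N$ with probability tending to one. Orthogonality of
the martingales gives, for each fixed $t$,
\begin{equation}\label{eq:causal}
 \E^\circ|\Pi\Xi|^2\le\frac T{\delta_N},\qquad
 \E^\circ R\Bigl(\sigma(t),\int_t^T\eps\,dM^\circ\Bigr)^2\le\frac TN.
\end{equation}

Let $\Lambda_N^\circ=(C^\circ,K^\circ)$ be defined as in
\eqref{eq:empirical}, averaging over the first $N$ sites and using
$M^\circ$. Since $|M_i-M_i^\circ|\le|b_i|n_i$, the uniform distance between
$\Lambda_N$ and $\Lambda_N^\circ$ is $o(1)$. Lemma~\ref{lem:subspace} and
\eqref{eq:frozen} give, for fixed $r$ and $t$,
\begin{equation}\label{eq:perp-covariance}
 R(\Pi^\perp\sigma(t),\Pi^\perp\sigma(r))=C^\circ(t,r)-Q+o(1).
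\end{equation}
The left side is a positive semidefinite kernel. This proves admissibility
of the limits.

\emph{3. Separation of the frozen component.}
Put $b^\perp=\Pi^\perp b$. Let $\overline Z\ge1$ be the average of $Z$ over
$b^\perp$ with the other variables fixed. Over $b^\perp$, the covariance of
$\cosh(b\cdot\tau)$ and $\cosh(b\cdot\tau')$ is at most
\[
 L\,e^{|b\cdot\Pi\tau|+|b\cdot\Pi\tau'|}\,|R(\Pi^\perp\tau,\Pi^\perp\tau')|.
\]
Thus \eqref{eq:rank} gives $\E^\circ(Z-\overline Z)^2\le L\sqrt{\delta_N}$.
By \eqref{eq:frozen} and \eqref{eq:causal},
\[
 b\cdot\sigma(t_j)=x_N+b^\perp\cdot\sigma(t_j)+o(1),\qquad
 b\cdot\Xi=b^\perp\cdot\Xi+o(1).
\]
Set $w=\Pi^\perp(\eps_0\sigma(0)+\Xi)$ and $v_0=\beta^2(1-Q)$. By
\eqref{eq:causal} and \eqref{eq:perp-covariance},
$|w|^2/N=1-Q+|\Xi|^2/N+o(1)$. Combining these relations with
\eqref{eq:lan}, we find that $D-\widetilde D=o(1)$, where
\[
 \widetilde D=\one_{\{|\Xi|^2\le(T+1)N\}}\,
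 \frac{e^{\eps_0x_N+v_0/2}}{\overline Z}\,
 \exp\Bigl\{b^\perp\cdot w-\frac{\beta_N^2|w|^2}{2N}\Bigr\}
 \prod_{j=1}^n2p\bigl(\eps_j\mid x_N+b^\perp\cdot\sigma(t_j)\bigr).
\]
Gaussian exponential moments bound $\widetilde D$ in $L^2$. Hence
$\E^\circ|D-\widetilde D|\to0$.

\emph{4. Gaussian integration.}
Integrate over $b^\perp$ with everything else fixed. The variables $x_N$,
$\overline Z$, and $\Lambda_N^\circ$ do not depend on $b^\perp$. The
exponential factor in $\widetilde D$ shifts the mean of $b^\perp$ by
$\beta_N^2w/N$. After this shift, the variables $b^\perp\cdot\sigma(t_j)$ are
Gaussian with covariances $\beta^2(C^\circ(t_j,t_l)-Q)+o(1)$ and means
\[
 \beta_N^2R(\sigma(t_j),w)
 =\beta^2\bigl(C^\circ(t_j,0)-Q\bigr)\eps_0
 +\beta^2\sum_{l<j}\eps_l\bigl(K^\circ(t_j,t_{l+1})-K^\circ(t_j,t_l)\bigr)+o(1).
\]
Here we used \eqref{eq:perp-covariance}, and \eqref{eq:causal} to discard
$\Pi\Xi$ and the part of $\Xi$ after time $t_j$. These are the parameters
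in \eqref{eq:two-time-field}. After the integration, the integrand is
bounded by $L2^ne^{|x_N|}$, so the errors and the indicator may be removed.
Averaging over the signs and the clock gives
\[
 \E[\Psi(\Lambda_N,x_N)f]
 -\E^\circ\Bigl[\frac{e^{v_0/2}\cosh x_N}{\overline Z}\,
   \Psi(\Lambda_N^\circ,x_N)\,\mathbf E_{\Lambda_N^\circ,x_N}f\Bigr]
 \longrightarrow0.
\]
The function $(\Lambda,x)\mapsto\mathbf E_{\Lambda,x}f$ is bounded and
uniformly continuous. We may therefore apply the last formula again with
$(\Psi,f)$ replaced by $(\Psi\cdot\mathbf E_{\Lambda,x}f,1)$. The reference
expectations in the two formulas coincide, which proves \eqref{eq:cavity}.
\end{proof}

\subsection{Closing the equations}\label{subsec:closing}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Pass to a subsequence along which $(\Lambda_N,x_N)$ converges in law to
$(\Lambda,x)$, and write $\Lambda=(C,K)$. Let $\Psi$ be a bounded Lipschitz
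function of $\Lambda$ alone. The sites are exchangeable, and $\Lambda_N$ is
unchanged by permuting them. Inside an expectation against
$\Psi(\Lambda_N)$, we may thus replace an observable at the last site by
its average over all sites.

First apply this to $\psi(Y_{N+1})$ at time zero. Under
$\mathbf E_{\Lambda,x}$ we have $Y_0=x+\eta_0+v_0\eps_0$, which has density
$\mathsf p_{v_0}(x,\cdot)$. Propositions~\ref{prop:fields} and
\ref{prop:cavity} give
\[
 \E\Bigl[\Psi(\Lambda)\int\psi(y)\,\mathsf p_{v_0}(x,y)\,dy\Bigr]
 =\E\Psi(\Lambda)\,\E\psi(X_1).
\]
If $\nu$ is the conditional law of $x$ given $\Lambda$, then
$\int\mathsf p_{v_0}(x,\cdot)\,\nu(dx)$ is therefore the density of $X_1$.
By \eqref{eq:transition}, this determines the convolution of $\varphi_{v_0}$
with the finite measure $\sech x\,\nu(dx)$. Taking Fourier transforms
shows that it determines $\nu$. Hence $\nu$ is almost surely the law of
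$X_Q$.

Next apply the same replacement to $\sigma_{N+1}(t)\sigma_{N+1}(r)$ and to
$\sigma_{N+1}(t)M_{N+1}(r)$. The second observable is bounded by $2n$ and
may be truncated in $n$. Their site averages are the components of
$\Lambda_N$. Thus $\Lambda$ almost surely solves \eqref{eq:two-time}, first
at rational times and then everywhere by continuity. By
Lemma~\ref{lem:volterra}, $\Lambda$ is deterministic and does not depend on
the subsequence. Hence $\Lambda_N\to\Lambda$ uniformly in probability, and
the expectations converge as well.

It remains to use reversibility. Let $P_t=e^{t\mathcal L}$ be the Glauber
semigroup at fixed disorder, and put
$\bar c_N(t)=\E\langle\sigma_1P_t\sigma_1\rangle$ for the system of size
$N+1$. Then $\E\sigma_1(t)\sigma_1(r)=\bar c_N(t-r)$. By the spectral
theorem, $\bar c_N$ is the Laplace transform of a probability measure on
$[0,\infty)$. Since $-\mathcal L\sigma_1=\sigma_1-\tanh Y_1$, summing over
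the update times of site $1$ gives
\[
 \E\sigma_1(t)M_1(r)
 =\int_0^r\E\langle(P_{t-t'}\sigma_1)(-\mathcal L\sigma_1)\rangle\,dt'
 =\bar c_N(t-r)-\bar c_N(t).
\]
It follows that $C(t,r)=C(t-r)$ for a continuous, completely monotone
function $C$, and that $K(t,r)=C(t-r)-C(t)$. This is
\eqref{eq:stationary-data}, so $C$ solves \eqref{eq:self-consistent}.
Uniqueness was shown in Lemma~\ref{lem:volterra}.
\end{proof}

Positive definiteness of $C-Q$ implies $C(\infty)\ge Q$. The function
$g=\beta^2(C-Q)$ therefore has a representation
\begin{equation}\label{eq:spectral}
 g(t)=\int_{[0,\infty)}e^{-\omega|t|}\,\rho(d\omega),
\end{equation}
where $\rho$ is a nonnegative measure of total mass at most $\beta^2$.

\section{A low-frequency expansion}\label{sec:expansion}
In this section $g$ is at first an arbitrary nonzero function of the form
\eqref{eq:spectral}, with $v=g(0)\le\beta^2$.
Section~\ref{subsec:bath} represents the single-spin process as a
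reversible Markov process. Section~\ref{subsec:resolvent} estimates its
resolvent, and Section~\ref{subsec:plateau} deduces
Theorem~\ref{thm:plateau}.

Recall the notation \eqref{eq:Ak}. Each $A_k(s)$ is the average of $g^k$
against the probability density $se^{-st}$. Consequently,
\begin{equation}\label{eq:moment-inequalities}
 A_1^2\le A_2,\qquad A_2^2\le A_1A_3,\qquad A_{k+1}\le vA_k,\qquad A_1\le v.
\end{equation}
Put
\[
 S(s;x)=s\int_0^\infty e^{-st}\bigl(c_g(t;x)-m^2\bigr)\,dt.
\]

\begin{proposition}\label{prop:expansion}
For every $s>0$ and $x\in\R$,
\begin{equation}\label{eq:dyson}
 S(s;x)=\frac{m_1^2A_1}{1+m_1A_1}+\frac{\mathcal R(s;x)}{(1+m_1A_1)^2},
\end{equation}
where
\begin{equation}\label{eq:remainder}
 \frac{m_2^2A_2^2}{2A_2+LA_3}\le\mathcal R(s;x)
 \le\Bigl(|m_2|\sqrt{A_2/2}+L\sqrt{A_3+s}\Bigr)^2.
\end{equation}
The constant $L$ depends only on $\beta$.
\end{proposition}

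By Lemma~\ref{lem:volterra}, $c_g(t;x)$ is continuous under locally uniform
convergence of $g$. The quantities $S$ and $A_k$ are therefore continuous
under weak convergence of $\rho$. It suffices to prove the proposition when
$\rho$ has finitely many atoms, all in $(0,\infty)$. By symmetry we may also
assume $x\ge0$.

\subsection{A reversible representation}\label{subsec:bath}
Write $\rho=\sum_{k\le d}e_k^2\delta_{\omega_k}$, and put
$e=(e_1,\ldots,e_d)$ and $\Omega=\operatorname{diag}(\omega_k)$. Thus
$g(t)=e\cdot\exp(-|t|\Omega)e$ and $|e|^2=v$. Consider the Markov process
$(\eps,z)$ on $\{-1,1\}\times\R^d$ in which
\[
 dz=-\Omega(z-\eps e)\,dt+\sqrt{2\Omega}\,dW
\]
and $\eps$ is redrawn at rate one from $p(\,\cdot\mid x+e\cdot z)$. Here $W$
is a standard Brownian motion in $\R^d$. Both moves are reversible for the
probability measure
\[
 \pi(\eps,dz)\propto\exp\{\eps(x+e\cdot z)-|z|^2/2\}\,dz.
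\]
Under $\pi$, the sign $\eps$ takes the values $\pm1$ with probabilities
$p_\pm=(1\pm m)/2$, and $z=\eps e+\zeta$ for an independent standard
Gaussian vector $\zeta$. Start the process from $\pi$ and solve the linear
equation for $z$. This shows that $x+e\cdot z(t)$ is the field
\eqref{eq:single-spin}. Hence $\eps(\cdot)$ is the single-spin process.

The Dirichlet form is
\[
 \mathcal E(f)=\pi(\nabla f\cdot\Omega\nabla f)+\pi\bigl(\Var(f\mid z)\bigr).
\]
Equip its domain with the Hilbert norm
$\|f\|_s^2=\pi(f^2)+\mathcal E(f)/s$, and let $(\cdot,\cdot)_s$ be the inner
product. Put $\bar\eps=\eps-m$ and $\bar z=z-me=\bar\eps e+\zeta$. By the
spectral theorem, $S(s;x)$ is the squared norm of the linear functional
$f\mapsto\pi(\bar\eps f)$ on this Hilbert space. We note that
$\pi(\bar\eps^2)=m_1$ and $\pi(\bar\eps^3)=m_2$.

\subsection{Estimates for the resolvent}\label{subsec:resolvent}

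\begin{proof}[Proof of Proposition~\ref{prop:expansion}]
\emph{1. The linear part.}
Let $w=(I+\Omega/s)^{-1}e$, so that $w\cdot e=A_1$. Define
\[
 f_1=\frac{m_1}{1+m_1A_1}\,w\cdot\bar z,\qquad
 \ell(f)=\pi(\bar\eps f)-m_1\pi(e\cdot\nabla f).
\]
Gaussian integration by parts in $\zeta$ gives
\[
 (w\cdot\bar z,f)_s
 =A_1\pi(\bar\eps f)+\pi(w\cdot\nabla f)+\pi(w\cdot\Omega\nabla f)/s
 =A_1\pi(\bar\eps f)+\pi(e\cdot\nabla f).
\]
Therefore
\[
 \pi(\bar\eps f)=(f_1,f)_s+\frac{\ell(f)}{1+m_1A_1}.
\]
We have $\ell(f_1)=0$, so the two functionals on the right are orthogonal.
Moreover, $\|f_1\|_s^2=\pi(\bar\eps f_1)=m_1^2A_1/(1+m_1A_1)$. This proves
\eqref{eq:dyson}, with
\[
 \mathcal R(s;x)=\sup_{f\ne0}\ell(f)^2/\|f\|_s^2.
\]

\emph{2. The lower bound.}
Let $U$ be the matrix with entries
$U_{kl}=se_ke_l/(s+\omega_k+\omega_l)$, so that $e\cdot Ue=A_2$. Take
\[
 f=\bar z\cdot U\bar z-\tr U
 =(\zeta\cdot U\zeta-\tr U)+2\bar\eps\,\zeta\cdot Ue+\bar\eps^2A_2.
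\]
Then $\ell(f)=m_2A_2$. Since $f$ depends only on $z$, the second term of
$\mathcal E(f)$ vanishes. Given $\eps$, the three terms in $f$ are Hermite
polynomials of different degrees in $\zeta$. Hence
\[
 \|f\|_s^2=2A_2+4m_1\sum_k\frac{s+\omega_k}s\,(Ue)_k^2+\pi(\bar\eps^4)A_2^2.
\]
We have $(Ue)_k=se_kA_1(s+\omega_k)/(s+\omega_k)$. By
\eqref{eq:moment-inequalities}, the sum over $k$ is at most
\[
 \sum_k\frac{se_k^2}{s+\omega_k}\,A_2(s+\omega_k)=A_3(s),
\]
and $A_2^2\le vA_3$. Thus $\|f\|_s^2\le2A_2+LA_3$, which gives the lower
bound in \eqref{eq:remainder}.

\emph{3. The upper bound.}
Let $\|f\|_s=1$, write $f_\pm=f(\pm1,\cdot)$, and define the entire functions
\[
 \phi_\pm(r)=\E f_\pm(re+\zeta)=\E\bigl[f_\pm(\zeta)\,e^{re\cdot\zeta-r^2v/2}\bigr].
\]
In terms of these functions,
\begin{equation}\label{eq:ell}
 \ell(f)=\frac{m_1}2\bigl(\phi_+(1)-\phi_-(-1)\bigr)
 -m_1\bigl(p_+\phi_+'(1)+p_-\phi_-'(-1)\bigr).
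\end{equation}

The diffusion part of $\mathcal E$ controls their higher derivatives. Put
\[
 n_\pm^2=\E\bigl[(f_\pm^2+\nabla f_\pm\cdot\Omega\nabla f_\pm/s)(\pm e+\zeta)\bigr],
 \qquad\text{so that}\qquad p_+n_+^2+p_-n_-^2\le1.
\]
We have $\phi_\pm^{(k)}(\pm1)=\E[f_\pm(\pm e+\zeta)I_k]$, where $I_k$ is the
$k$th Wick power of $e\cdot\zeta$. Under the Ornstein--Uhlenbeck process with
rates $\Omega$, the autocorrelation of $I_k$ is $k!\,g(t)^k$. The spectral
theorem therefore gives
\begin{equation}\label{eq:hermite}
 |\phi_\pm^{(k)}(\pm1)|\le\sqrt{k!\,A_k}\;n_\pm\qquad(k\ge1).
\end{equation}
Since $x\ge0$, we have $p_+\ge1/2$ and $n_+\le\sqrt2$. Expand $\phi_+'''$ in
its Taylor series at $r=1$, and use $A_k\le v^{k-3}A_3$ for $k\ge3$. This
yields
\begin{equation}\label{eq:third}
 \sup_{|r|\le1}|\phi_+'''(r)|\le L\sqrt{A_3}.
\end{equation}

The jump part of $\mathcal E$ controls the difference $\phi_+-\phi_-$. The
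density of $z$ relative to the law of $\zeta$ is
$e^{-v/2}\cosh(x+e\cdot z)/\cosh x$, and
$\Var(f\mid z)=\frac14\sech^2(x+e\cdot z)(f_+-f_-)^2$. Using
$\sech(x+y)\ge e^{-|y|}\sech x$, we obtain
\[
 s\ge\pi\bigl(\Var(f\mid z)\bigr)
 \ge\frac{m_1}4\,\E\bigl[e^{-v/2-|e\cdot\zeta|}(f_+-f_-)^2(\zeta)\bigr].
\]
Differentiate the second formula for $\phi_\pm$ and apply Cauchy--Schwarz.
Since $e\cdot\zeta$ has variance $v\le\beta^2$, we get
\begin{equation}\label{eq:matching}
 \sup_{|r|\le1}|(\phi_+-\phi_-)^{(k)}(r)|\le L\sqrt{s/m_1}\qquad(k=0,1,2).
\end{equation}

By \eqref{eq:matching}, replacing $\phi_-$ by $\phi_+$ in \eqref{eq:ell}
costs at most $L\sqrt s$. An integration by parts then gives
\[
 \ell(f)=-\frac{m_1}2\int_{-1}^1(r+m)\,\phi_+''(r)\,dr+O(\sqrt s).
\]
By \eqref{eq:third} and \eqref{eq:matching}, we may replace $\phi_+''(r)$ in
this integral by the constant $p_+\phi_+''(1)+p_-\phi_-''(-1)$, at a cost
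$L\sqrt{A_3+s}$. Thus
\[
 \ell(f)=\frac{m_2}2\bigl(p_+\phi_+''(1)+p_-\phi_-''(-1)\bigr)
 +O\bigl(\sqrt{A_3+s}\bigr).
\]
By \eqref{eq:hermite}, the expression in parentheses has absolute value at
most $\sqrt{2A_2}\,(p_+n_++p_-n_-)\le\sqrt{2A_2}$. This proves the upper
bound in \eqref{eq:remainder}.
\end{proof}

\subsection{The Edwards--Anderson parameter}\label{subsec:plateau}
From now on, $g=\beta^2(C-Q)$ with $C$ as in Theorem~\ref{thm:limit}.

\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
Put $q=C(\infty)\in[Q,1]$ and $v=\beta^2(q-Q)$. Write $g=v+g_0$, where $g_0$
has the form \eqref{eq:spectral} and tends to zero at infinity. The noise
in \eqref{eq:single-spin} splits as $\sqrt v\,\zeta+\eta_0(t)$, where $\zeta$
is standard Gaussian and $\eta_0$ has covariance $g_0$. The field is then
the same as for the kernel $g_0$ with $x$ replaced by
\[
 x'=x+v\eps(0)+\sqrt v\,\zeta.
\]
When $x=X_Q$, the description following \eqref{eq:transition} shows that
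$x'$ has the law of $X_q$, and that $\eps(0)$ has mean $\tanh x'$ given $x'$.
Therefore $C(t)=\E\,c_{g_0}(t;X_q)$.

For the kernel $g_0$, each $A_k(s)$ tends to zero as $s\downarrow0$.
Proposition~\ref{prop:expansion} gives $S(s;x)\to0$ uniformly in $x$. (If
$g_0=0$, this is immediate from \eqref{eq:single-spin}.) Hence
\[
 q=\lim_{s\downarrow0}s\int_0^\infty e^{-st}C(t)\,dt=\E\tanh^2X_q=\Gamma(q).
\]
Lemma~\ref{lem:scalar} now forces $q=Q$.

For the second assertion, take the projection $\Pi$ for $G_N$. Let
$\delta_N\to0$ so slowly that $t_N/(N\delta_N)\to0$, and put
$w=\Pi^\perp\sigma$. By Lemma~\ref{lem:subspace} and \eqref{eq:frozen},
\[
 C_N(t)-Q-R(w(0),w(t))\longrightarrow0\quad\text{in probability},
\]
both for fixed $t$ and for $t=t_N$. By reversibility,
\[
 \E R(w(0),w(t))^2=\frac1{N^2}\sum_{i,j}\E\langle w_iw_j\,P_t(w_iw_j)\rangle
\]
is nonincreasing in $t$. Its limit superior at $t=t_N$ is thus at most
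$(C(t)-Q)^2$ for every fixed $t$. Letting $t\to\infty$ completes the proof.
\end{proof}

\section{The relaxation exponent}\label{sec:exponent}
Section~\ref{subsec:relation} reduces the self-consistent equation to an
asymptotic relation between $A_1$ and $A_2$. Section~\ref{subsec:scaling}
classifies the exact solutions of this relation and deduces that $g$ is
regularly varying with index $-a$. Section~\ref{subsec:amplitude} shows
that $t^ag(t)$ converges.

\subsection{The relation between the first two transforms}\label{subsec:relation}

\begin{lemma}\label{lem:relation}
For $0<s\le1$,
\begin{equation}\label{eq:relation}
 |A_1^2-\lambda A_2|\le L\Bigl(A_1A_2+\sqrt{A_2(A_3+s)}+A_3+s\Bigr).
\end{equation}
Moreover, $A_1(s)^2/A_2(s)\to\lambda$ as $s\downarrow0$.
\end{lemma}

\begin{proof}
Equation~\eqref{eq:self-consistent} and $\E m^2=Q$ give
$A_1=\beta^2\E S(s;X_Q)$. Insert \eqref{eq:dyson} and use
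$\beta^2\E m_1^2=1$. The terms linear in $A_1$ cancel, leaving
\begin{equation}\label{eq:exact-relation}
 A_1^2\,\E\frac{m_1^3}{1+m_1A_1}=\E\frac{\mathcal R(s;X_Q)}{(1+m_1A_1)^2}.
\end{equation}
By \eqref{eq:remainder},
\[
 |\mathcal R-m_2^2A_2/2|\le L\Bigl(\sqrt{A_2(A_3+s)}+A_3+s\Bigr).
\]
Together with the third identity in \eqref{eq:marginal}, this proves
\eqref{eq:relation}.

We next show that $g$ is not square integrable. Since $\E m_2^2>0$ and
$A_3\le\beta^2A_2$, the lower bound in \eqref{eq:remainder} and
\eqref{eq:exact-relation} give $A_1^2\ge cA_2$. Since $g(0)>0$, we also have
$A_2\ge cs$ for $s\le1$. On the other hand, for every $r>0$,
\begin{equation}\label{eq:split}
 A_1(s)\le s\int_0^rg(t)\,dt+\sqrt{s/2}\;\|g\|_{L^2(r,\infty)}.
\end{equation}
If $g\in L^2$, this gives $A_1^2=o(s)$, a contradiction. Hence
$A_2(s)/s\to\infty$. By Theorem~\ref{thm:plateau}, $g(t)\to0$. Thus
$A_1\to0$ and $A_3\le o(A_2)+O(s)$, where the $O(s)$ term comes from a bounded
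time interval. The right side of \eqref{eq:relation} is therefore $o(A_2)$.
\end{proof}

\subsection{Scaling limits}\label{subsec:scaling}
For a completely monotone function $h$ on $(0,\infty)$ that is square
integrable near zero, define $A_k[h]$ as in \eqref{eq:Ak} for $k=1,2$. Let
$\mathscr H$ be the set of such $h\ne0$ for which $A_1[h]^2=\lambda A_2[h]$
at every $s>0$. Inverting the Laplace transform, this condition reads
\begin{equation}\label{eq:mct}
 (h*h)'(t)=\lambda h(t)^2\quad(t>0),\qquad
 (h*h)(t)=\int_0^th(r)h(t-r)\,dr.
\end{equation}
The set $\mathscr H$ is invariant under dilations of $t$ and under
multiplication by positive constants. It contains no constant function,
because $\lambda\ne1$. Its elements are thus positive, smooth, and strictly
decreasing.

\begin{lemma}\label{lem:compact}
Let $h_n$ be completely monotone and square integrable near zero. Suppose
that $A_1[h_n](1)=1$ and that $A_1[h_n](s)^2/A_2[h_n](s)\to\lambda$ for every
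$s>0$. Then a subsequence converges locally uniformly on $(0,\infty)$ to an
element of $\mathscr H$.
\end{lemma}

\begin{proof}
The sequence is bounded in $L^2(e^{-t}dt)$. By monotonicity and Helly's
theorem, a subsequence converges locally uniformly to a completely monotone
function $h$, which is square integrable near zero. The $L^2$ bound gives
$A_1[h_n]\to A_1[h]$ pointwise. In particular, $h\ne0$. Along a further
subsequence, the measures $h_n^2\,dt$ converge to $h^2\,dt+b\delta_0$ on
bounded intervals, for some $b\ge0$. Hence
\[
 A_1[h](s)^2=\lambda\bigl(A_2[h](s)+bs\bigr).
\]
For every $r>0$, we have
$A_1[h](s)\le\sqrt{s/2}\,\|h\|_{L^2(0,r)}+h(r)$. It follows that
$A_1[h](s)^2=o(s)$ as $s\to\infty$, so $b=0$.
\end{proof}

We now put \eqref{eq:mct} in a monotone form. Let $f_1,f_2$ be smooth,
strictly decreasing, integrable functions on $(0,1]$ with
$f_1(1)=f_2(1)=1$. Define
\[
 \mathcal A(f_1,f_2)=\int_0^1(f_1(r)-1)\bigl(-f_2'(1-r)\bigr)\,dr.
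\]
If $\tau_i(y)$ is the length of $\{f_i>y\}$, then $\mathcal A(f_1,f_2)$ is the
area of
\[
 \{(y_1,y_2)\in(1,\infty)^2:\tau_1(y_1)+\tau_2(y_2)>1\}.
\]
In particular, $\mathcal A$ is symmetric. Writing
$\mathcal A(f)=\mathcal A(f,f)$, we obtain
\begin{equation}\label{eq:comparison}
 \mathcal A(f_1)-\mathcal A(f_2)
 =\int_0^1(f_1-f_2)(r)\,\bigl|(f_1+f_2)'(1-r)\bigr|\,dr.
\end{equation}
Thus $f_1\le f_2$ implies $\mathcal A(f_1)\le\mathcal A(f_2)$, with equality
only if $f_1=f_2$.

For a nonconstant completely monotone $h$ that is integrable near zero,
let $h_t(r)=h(tr)/h(t)$ on $(0,1]$. Differentiating
$h*h(t)=2\int_0^{t/2}h(r)h(t-r)\,dr$ gives
\[
 (h*h)'(t)=h(t/2)^2+2\int_0^{t/2}h(r)h'(t-r)\,dr.
\]
Split the integral defining $\mathcal A(h_t)$ at $r=1/2$ and integrate by
parts on $[1/2,1]$. Comparing with the last display yields
\begin{equation}\label{eq:area}
 (h*h)'(t)=h(t)^2\bigl(1-\mathcal A(h_t)\bigr).
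\end{equation}
Hence $\mathcal A(h_t)=1-\lambda$ for all $h\in\mathscr H$ and $t>0$. For
$h(t)=t^{-b}$ with $0<b<1/2$, the beta integral and \eqref{eq:area} give
\begin{equation}\label{eq:power-area}
 \mathcal A(r\mapsto r^{-b})=1-\lambda(b).
\end{equation}

\begin{proposition}\label{prop:liouville}
Every $h\in\mathscr H$ is a constant multiple of $t^{-a}$.
\end{proposition}

\begin{proof}
Fix $k>1$, and let $K$ be the supremum of $h(t)/h(kt)$ over $h\in\mathscr H$
and $t>0$. By the invariances of $\mathscr H$, we may restrict to $t=1$ and
$A_1[h](1)=1$. Lemma~\ref{lem:compact} then shows that the supremum is
attained at $t=1$ by some $h\in\mathscr H$.

For this $h$, we have $h(r)\le Kh(kr)$ for all $r$, with equality at $r=1$.
Equivalently, $h_1\le h_k$ on $(0,1]$. Both functions have area $1-\lambda$,
so $h_1=h_k$ by \eqref{eq:comparison}. Thus $h(r)=Kh(kr)$ for $0<r\le1$.

Write $K=k^b$. The function $t^bh(t)$ is then periodic in $\log t$ on
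$(0,1]$. We have $b>0$ because $h$ is strictly decreasing, and $b<1/2$
because $h$ is square integrable near zero. If $t\le1$ maximizes $t^bh(t)$,
then $h_t(r)\le r^{-b}$ on $(0,1]$. By \eqref{eq:power-area}, this gives
$1-\lambda\le1-\lambda(b)$. A minimizer gives the reverse inequality. Hence
$\lambda(b)=\lambda$, so $b=a$ and $K=k^a$.

The same argument, with the first inequalities reversed, shows that the
infimum of $h(t)/h(kt)$ is also $k^a$. Therefore $h(kt)=k^{-a}h(t)$ for all
$h\in\mathscr H$, $t>0$, and $k>1$.
\end{proof}

By Lemma~\ref{lem:relation}, Lemma~\ref{lem:compact} applies to the functions
$g(T\,\cdot)/A_1(1/T)$ along any sequence $T\to\infty$.
Proposition~\ref{prop:liouville} identifies their limits and gives
\begin{equation}\label{eq:regular}
 \lim_{T\to\infty}\frac{g(Tt)}{g(T)}=t^{-a},
 \qquad\text{locally uniformly in }t>0.
\end{equation}
Thus $g$ is regularly varying with index $-a$. By standard properties of
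such functions \cite[Chapter~1]{BGT},
\begin{equation}\label{eq:karamata}
 g(t)=t^{-a+o(1)}\quad(t\to\infty),\qquad
 \int_0^Tg(t)\,dt\le LTg(T)\quad(T\ge1).
\end{equation}

\subsection{Convergence of the amplitude}\label{subsec:amplitude}
We first convert \eqref{eq:relation} into an estimate at a fixed time.

\begin{lemma}\label{lem:pointwise}
There is $\kappa\in(0,1/4]$ such that
$|\mathcal A(g_t)-(1-\lambda)|\le Lt^{-\kappa}$ for all $t\ge1$.
\end{lemma}

\begin{proof}
Put $F=A_1^2-\lambda A_2$. As $s\downarrow0$, \eqref{eq:karamata} gives
\[
 A_1=s^{a+o(1)},\qquad A_2=s^{2a+o(1)},\qquad A_3\le s^{\min(3a,1)+o(1)}.
\]
Since $0<a<1/2$, \eqref{eq:relation} shows that
$|F(s)|\le Ls^{2a+\kappa_0}$ for some $\kappa_0>0$. As $F$ is bounded, this
holds for all $s>0$.

The formulas
\[
 A_1(s)=\int\frac{s\,\rho(d\omega)}{s+\omega},\qquad
 A_2(s)=\iint\frac{s\,\rho(d\omega)\rho(d\omega')}{s+\omega+\omega'}
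\]
extend $F$ analytically to $\mathbb C\setminus(-\infty,0]$. In the sector
$|\arg s|\le7\pi/8$, we have $|s+\omega|\ge c(|s|+\omega)$. Hence
$|F(s)|\le LA_2(|s|)$ there. In particular, $F$ is bounded in the sector,
and $|F(s)|\le L|s|^{2a-\kappa_0/12}$.

On the strip $0\le y\le7\pi/8$, consider the subharmonic function
\[
 \log|F(e^{x+iy})|
 -x\Bigl(2a+\kappa_0-\frac{13\kappa_0}{12}\cdot\frac{8y}{7\pi}\Bigr).
\]
It is bounded above on the two boundary lines and by $L(1+|x|)$ inside. By
the Phragm\'en--Lindel\"of principle, it is bounded above on the strip.
Taking $y=3\pi/4$ and using conjugation symmetry gives
\[
 |F(s)|\le L|s|^{2a+\kappa_0/14}\qquad\text{when }|\arg s|=3\pi/4.
\]

The function $F(s)/s$ is the Laplace transform of the bounded continuous
function $(g*g)'-\lambda g^2$. Since $F$ is bounded in a sector of
half-angle greater than $\pi/2$, the inversion integral may be taken along
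the rays $|\arg s|=3\pi/4$ \cite[Theorem~2.6.1]{ABHN}. The contour may pass
through the origin, where $F(s)/s$ is integrable. Therefore
\[
 |(g*g)'(t)-\lambda g(t)^2|
 \le L\int_0^\infty e^{-rt/\sqrt2}\,r^{2a+\kappa_0/14-1}\,dr
 \le Lt^{-2a-\kappa_0/14}.
\]
Divide by $g(t)^2=t^{-2a+o(1)}$ and use \eqref{eq:area}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Put $\chi(t)=t^ag(t)$. We must show that $\chi$ has a finite positive limit.
Apply \eqref{eq:comparison} to $g_t$ and $r\mapsto r^{-a}$. By
\eqref{eq:power-area} and Lemma~\ref{lem:pointwise},
\begin{equation}\label{eq:averaging}
 \left|\int_0^1\Bigl(\frac{\chi(tr)}{\chi(t)}-1\Bigr)r^{-a}\,W_t(r)\,dr\right|
 \le Lt^{-\kappa},\qquad
 W_t(r)=|g_t'(1-r)|+a(1-r)^{-a-1}.
\end{equation}
We have $W_t\ge a$ on $(0,1)$. By convexity of $g$ and \eqref{eq:regular},
$W_t\le L$ on $(0,1/4]$ for $t\ge1$.

Fix $\delta\in(0,1/4)$. For $t\ge T\ge1$, define the barriers
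\[
 b_\pm(t)=1\pm\delta\bigl(2-(T/t)^\kappa\bigr).
\]
We claim that, if $T$ is large, then $\chi(t)/\chi(T)$ stays strictly between
$b_-(t)$ and $b_+(t)$ for all $t\ge T$. Suppose that this fails for arbitrarily
large $T$, and let $t$ be the first time of contact. By \eqref{eq:regular},
$t/T\to\infty$ as $T\to\infty$. In particular, we may assume $t\ge4T$.

Suppose the contact is with $b_+$. For $T/t\le r\le1$,
\[
 \frac{\chi(tr)}{\chi(t)}\le\frac{b_+(tr)}{b_+(t)}\le1.
\]
For $1/4\le r\le1/2$, the middle expression is at most
$1-c\delta(T/t)^\kappa$. The range $[T/t,1]$ thus contributes at most
$-c\delta(T/t)^\kappa$ to the integral in \eqref{eq:averaging}. If the contact
is with $b_-$, the same reasoning shows that it contributes at least
$c\delta(T/t)^\kappa$.

In both cases $\chi(t)\ge\chi(T)/2$. By \eqref{eq:karamata}, the contribution
of $(0,T/t)$ has absolute value at most
\[
 \frac{Lt^{a-1}}{\chi(T)}\int_0^Tg(r)\,dr+L(T/t)^{1-a}\le L(T/t)^{1-a}.
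\]
Hence \eqref{eq:averaging} gives
\[
 c\delta\le L(T/t)^{1-a-\kappa}+LT^{-\kappa}.
\]
Since $1-a-\kappa>0$, the right side tends to zero as $T\to\infty$. This
contradiction proves the claim.

We have shown that, for each $\delta$, there is $T$ such that
$|\chi(t)/\chi(T)-1|\le2\delta$ for all $t\ge T$. Thus $\log\chi(t)$ converges
to a finite limit. Since $C-Q=g/\beta^2$, the theorem follows with
$c_\beta=\beta^{-2}\lim_{t\to\infty}\chi(t)$.
\end{proof}

\end{document}
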